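# Knot distortion and the zeros of the Alexander polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pardon's conjecture that the distortion of the torus knots $T_{2,q}$ tends to infinity. More generally, if the Alexander polynomial of a knot $K$ vanishes at $e^s$, then $K$ has distortion at least $2|s|^{-1/2}-C$, where $C$ is an absolute constant. Thus $T_{p,q}$ has distortion at least $\sqrt{2pq/\pi}-C$, and so does every knot that has $T_{p,q}$ as a summand or is concordant to it. We also show that, for every curve representing $K$, the product of distortion and conformal length is at least $c/|s|$. This is sharp up to a constant factor for $T_{2,q}$.

## 1. Introduction

The *distortion* of a rectifiable simple closed curve $\Gamma\subset\mathbb R^3$ is
$$\delta(\Gamma)=\sup_{x\ne y\in\Gamma}\frac{d_\Gamma(x,y)}{|x-y|},$$
where $d_\Gamma$ is distance along $\Gamma$. For a tame knot $K$, let $\delta(K)$ be the infimum of $\delta(\Gamma)$ over all rectifiable representatives. The *conformal length* of $\Gamma$ is
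$$\lambda(\Gamma)=\sup_{x\in\mathbb R^3,\ r>0}\frac{\operatorname{length}(\Gamma\cap B(x,r))}{r}.$$
Two points of $\Gamma\cap B(x,r)$ are within distance $2r\delta(\Gamma)$ along $\Gamma$, so
$$\lambda(\Gamma)\le 4\delta(\Gamma).\tag{1}$$
By Crofton's formula, the ratio defining $\lambda$ is four times the mean number of points in which a random plane through the ball cuts $\Gamma\cap B(x,r)$. In particular, $\lambda(\Gamma)\le4n$ if almost every plane meets $\Gamma$ at most $n$ times.

### Previous results

Gromov [9] asked whether distortion is bounded over all knots. The main known lower bounds are as follows.

* Denne and Sullivan [5] proved $\delta(K)\ge5\pi/3$ for every nontrivial knot.
* Pardon [12] answered Gromov's question by proving $\delta(T_{p,q})\ge\min(p,q)/160$, as a case of a bound for knots on surfaces.
* Gromov and Guth [10] found other knots of large distortion, using hyperbolic branched covers.
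* Blair, Campisi, Taylor and Tomova [1] gave a lower bound proportional to the minimum of bridge number and bridge distance.
* Vasudevan [16] proved $\delta(T_{p,p+1}\#L)\ge cp$ uniformly in the knot $L$.

None of these bounds grows along $T_{2,q}$. These knots have bridge number two and have representatives of bounded conformal length. Pardon wrote that "surely $\lim_{p\to\infty}\delta(T_{2,p})=\infty$", but that a significant new idea seemed to be needed. The problem is still recorded as open in [16]. To my knowledge, the best previous lower bound for $\delta(T_{2,q})$ is the constant $5\pi/3$. In the other direction, Studer [14] proved $\delta(T_{2,q})\le7q/\log q$ for $q\ge50$.

### New results

Let $\Delta_K$ denote the Alexander polynomial.

**Theorem 1.** *There are absolute constants $c,C>0$ with the following property. Let $\Gamma$ be a rectifiable representative of a tame knot $K$, and let $s\in\mathbb C$ satisfy $\Delta_K(e^s)=0$. Then*

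$$\text{(a)}\quad \lambda(\Gamma)\,\delta(\Gamma)\ge\frac{c}{|s|},\qquad\qquad\text{(b)}\quad \delta(\Gamma)\ge\frac{2}{\sqrt{|s|}}-C.$$

Here $s\neq0$, because $\Delta_K(1)=\pm1$.

**Corollary 2.** *Let $p,q\ge2$ be coprime. Then*
$$\delta(K)\ge\sqrt{2pq/\pi}-C$$
*whenever $K$ is $T_{p,q}\#L$ for some knot $L$, or a $(p,q)$-cable of some knot, or a knot concordant to $T_{p,q}$. In particular,*
$$\delta(T_{2,q})\ge2\sqrt{q/\pi}-C\longrightarrow\infty .$$

This proves Pardon's conjecture. It also improves his bound for all but finitely many torus knots, and extends Vasudevan's theorem to all $p,q$.

**Corollary 3.** *Let $K_n$ be obtained from a knot $K$ by $n$ full twists along an unknotted circle having linking number $w\ge2$ with $K$. Then $\delta(K_n)\ge(1-o(1))\,w\sqrt{2|n|/\pi}$ as $|n|\to\infty$.*

**Corollary 4.** *If $K$ has genus at most $m$, the coefficients of its Conway polynomial satisfy*
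$$|a_{2k}(K)|\le\binom mk\bigl(C'\delta(K)^4\bigr)^k$$
*for an absolute constant $C'$. Consequently the twist knot with $n$ crossings has distortion at least a constant times $n^{1/4}$. Moreover, only finitely many alternating knots have genus and distortion below given bounds.*

Section 6 shows that, up to constant factors, (a) is sharp for all $T_{p,kp+1}$, including all $T_{2,q}$, and (b) is sharp for $T_{p,p+1}$. We do not determine the order of $\delta(T_{2,q})$ itself. It lies between $\sqrt q$ and $q/\log q$.

### The idea

The argument has a loose parallel in Izmestiev's method for hull numbers [11]. He measures a region of space by the subgroup that its meridians generate. He shows that a plane meeting a torus link in few points cuts off a region that is small in this sense. He then shows that a few small regions cannot account for the whole group.

His measure of size is the rank of the subgroup. This cannot detect $q$, since the group of $T_{2,q}$ is generated by two meridians. We use a metric quantity. By Burde [2] and de Rham [13], a zero $e^s$ of $\Delta_K$ gives a nonabelian action of the knot group on $\mathbb C$ by affine maps. Each meridian has one fixed point. We measure a region by how spread out the fixed points of its meridians are.

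In a suitable gauge, these fixed points form a nonconstant function $f$ on the curve. Lemmas 5–7 loosely resemble the principle that few intersections force smallness, with $\lambda$ as the intersection count. Izmestiev passes from local to global by Helly's theorem. We instead sum over all positions and scales. The outcome is that the $H^{1/2}$ seminorm of $f$ is at most $O(|s|\lambda\delta)$ times itself.

The analytic tools are classical: the Coulomb gauge, the Biot–Savart operator (see [4]), a weighted inequality of Fefferman–Phong type (compare [6]), and Douglas's formula for the $H^{1/2}$ seminorm. We prove the estimates we need.

## 2. Notation

We write $a\lesssim b$ if $a$ is at most an absolute constant times $b$. Functions and vector fields may be complex valued. Dot and cross products are bilinear, and $|\cdot|$ is the Hermitian norm.

We may assume that $D=\delta(\Gamma)$ is finite. Put $\lambda=\lambda(\Gamma)$ and $\Omega=\mathbb R^3\setminus\Gamma$. Rescale $\Gamma$ to have length $2\pi$, and let $\gamma:\mathbb T=\mathbb R/2\pi\mathbb Z\to\Gamma$ be an arclength parametrization. Let $d$ be the distance on $\mathbb T$, and let $\mu$ be arclength measure on $\Gamma$.

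Put $N(x)=1/(4\pi|x|)$ and define
$$Iu(x)=\int\frac{u(y)}{|x-y|^2}\,dy,\qquad \mathcal BV(x)=\operatorname{curl}(N*V)(x)=\frac1{4\pi}\int\frac{V(y)\times(x-y)}{|x-y|^3}\,dy.$$
Then $|\mathcal BV|\le I|V|/4\pi$. Also $\int V\cdot\mathcal BV'=\int V'\cdot\mathcal BV$ whenever $\int|V|\,I|V'|<\infty$.

The magnetic field of $\Gamma$ is
$$A_0(x)=\frac1{4\pi}\int_{\mathbb T}\frac{\gamma'(\tau)\times(x-\gamma(\tau))}{|x-\gamma(\tau)|^3}\,d\tau .$$
It is harmonic and curl-free on $\Omega$. By Gauss's formula, its integral around a loop in $\Omega$ is the linking number of the loop with $\Gamma$.

We smooth the current along $\Gamma$, rather than the curve itself. For $0<\varepsilon<1$, let $\varphi_\varepsilon\ge0$ be a smooth radial function of integral one supported in $B(0,\varepsilon)$. Set
$$\rho=\varphi_\varepsilon*\mu,\qquad d\nu=\rho\,dx,\qquad J(x)=\int_{\mathbb T}\varphi_\varepsilon(x-\gamma(\tau))\gamma'(\tau)\,d\tau,\qquad A=\mathcal BJ .$$
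These objects are smooth, $\nu$ has mass $2\pi$, and
$$|J|\le\rho,\qquad \operatorname{div}J=\operatorname{div}A=0,\qquad\operatorname{curl}A=J,\qquad\nu(B(x,r))\le\lambda r.$$
Since $A=\varphi_\varepsilon*A_0$, the mean value property gives $A=A_0$ at distance greater than $\varepsilon$ from $\Gamma$.

Finally, define
$$U_a(x)=\int\frac{d\nu(y)}{|x-y|^a}\quad(1<a<3),\qquad U=U_2,\qquad\|u\|^2=\int|u|^2\,U\,dx,$$
$$E_\varepsilon(u)=\iint\frac{|u(y)-u(z)|^2}{|y-z|^2}\,d\nu(y)\,d\nu(z).$$
We have $|A|\le U/4\pi$. For fixed $\varepsilon$, the function $U$ lies between two positive multiples of $(1+|x|)^{-2}$. The lower bound is uniform in $\varepsilon$.

## 3. Three estimates

For $a>1$ and $R>0$,
$$\int\max(R,|x-y|)^{-a}\,d\nu(y)=a\int_R^\infty\frac{\nu(B(x,r))}{r^{a+1}}\,dr\le\frac a{a-1}\lambda R^{1-a}.\tag{2}$$
The same holds for $\mu$.

For fixed $0<b<3$, the average of $|z-y|^{-b}$ over $z\in B(x,R)$ is at most a constant times $\max(R,|x-y|)^{-b}$. Apply this with $b=4/3$, and then with $b=8/3$ together with Minkowski's integral inequality. By (2), we get
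$$\operatorname*{avg}_{B(x,R)}U_{4/3}\lesssim\lambda R^{-1/3},\qquad\Bigl(\operatorname*{avg}_{B(x,R)}U^{4/3}\Bigr)^{3/4}\lesssim\min\Bigl(U(x),\frac\lambda R\Bigr).\tag{3}$$

**Lemma 5.** *There is an absolute constant $C_1$ such that*
$$I(U^{4/3})\le C_1\lambda U^{1/3}\qquad\text{and}\qquad\|\mathcal B(A\times V)\|\le C_1\lambda\|V\|$$
*for every vector field $V$ with $\|V\|<\infty$.*

*Proof.* Write $|x-y|^{-2}=2\int_{|x-y|}^\infty R^{-3}dR$ and use (3):
$$I(U^{4/3})(x)=\frac{8\pi}3\int_0^\infty\operatorname*{avg}_{B(x,R)}U^{4/3}\,dR\lesssim\int_0^\infty\min\Bigl(U(x),\frac\lambda R\Bigr)^{4/3}dR=4\lambda U(x)^{1/3}.$$
This is the first inequality. By Cauchy–Schwarz, it gives
$$|\mathcal B(A\times V)|^2\le\bigl(I(U|V|)\bigr)^2\le I(U^{4/3})\,I(U^{2/3}|V|^2)\le C_1\lambda U^{1/3}I(U^{2/3}|V|^2).$$
Multiply by $U$, integrate, and use the symmetry of $I$:
$$\|\mathcal B(A\times V)\|^2\le C_1\lambda\int U^{2/3}|V|^2\,I(U^{4/3})\le C_1^2\lambda^2\|V\|^2.\qquad\square$$

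For a continuous function $u$ on $\mathbb R^3$, define
$$u^*(x)=\frac1{U_{7/3}(x)}\int\frac{u(z)}{|x-z|^{7/3}}\,d\nu(z),\qquad\beta_u=\mathcal B(uJ)-u^*A .$$
Thus $u^*(x)$ is an average of the values of $u$ near the curve, as seen from $x$. The field $\beta_u(x)$ is controlled by the spread of those values.

**Lemma 6.** *There is an absolute constant $C_2$ such that $\|\beta_u\|^2\le C_2\lambda E_\varepsilon(u)$.*

*Proof.* We have $|\beta_u(x)|\le\int|u(y)-u^*(x)|\,|x-y|^{-2}d\nu(y)$. The Cauchy–Schwarz and Jensen inequalities give
$$|\beta_u(x)|^2\le U_{5/3}(x)\int\frac{|u(y)-u^*(x)|^2}{|x-y|^{7/3}}\,d\nu(y)\le\frac{U_{5/3}(x)}{U_{7/3}(x)}\iint\frac{|u(y)-u(z)|^2\,d\nu(y)\,d\nu(z)}{|x-y|^{7/3}|x-z|^{7/3}} .$$
By Hölder's inequality, $U\le U_{4/3}^{1/3}U_{7/3}^{2/3}$ and $U_{5/3}\le U_{4/3}^{2/3}U_{7/3}^{1/3}$. Hence $UU_{5/3}/U_{7/3}\le U_{4/3}$. It therefore suffices to show that
$$\int\frac{U_{4/3}(x)\,dx}{|x-y|^{7/3}|x-z|^{7/3}}\lesssim\frac\lambda{r^2},\qquad r=|y-z|.$$

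By symmetry, we may restrict to the half-space $|x-y|\le|x-z|$. There $|x-z|\ge\max(|x-y|,r/2)$. By (3), the shell $R/2\le|x-y|<R$ contributes at most a constant times
$$\lambda R^{8/3}\cdot R^{-7/3}\max(R,r)^{-7/3}.$$
The sum over $R=2^jr$, $j\in\mathbb Z$, is $\lesssim\lambda r^{-2}$. $\square$

For a continuous function $f$ on $\mathbb T$, put $\hat f(n)=\frac1{2\pi}\int f(\tau)e^{-in\tau}d\tau$ and
$$E(f)=\iint\frac{|f(\sigma)-f(\tau)|^2}{|\gamma(\sigma)-\gamma(\tau)|^2}\,d\sigma\,d\tau,\qquad Q(f)=\sum_{n\in\mathbb Z}|n||\hat f(n)|^2 .$$
Parseval's identity and $\int_{\mathbb T}|e^{in\tau}-1|^2|e^{i\tau}-1|^{-2}d\tau=2\pi|n|$ give Douglas's formula
$$\iint\frac{|f(\sigma)-f(\tau)|^2}{|e^{i\sigma}-e^{i\tau}|^2}\,d\sigma\,d\tau=4\pi^2Q(f).\tag{4}$$
The next lemma is where the size of the distortion enters.

**Lemma 7.** *Let $M=\min(D^2,\,43\lambda D)$. Then $E(f)\le4\pi^2MQ(f)$.*

*Proof.* Let $S=\iint|f(\sigma)-f(\tau)|^2d(\sigma,\tau)^{-2}\,d\sigma\,d\tau$. By (4), $S\le4\pi^2Q(f)$. By the definition of distortion, $E(f)\le D^2S$. It remains to prove $E(f)\le43\lambda DS$.

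For $\ell=2^{-j}\pi$ with $j\ge0$, put
$$P_\ell=\{(\sigma,\tau):\ell/2<d(\sigma,\tau)\le\ell\},\qquad m_\ell(\sigma)=\frac1\ell\int_{d(\sigma,\theta)\le\ell}|f(\sigma)-f(\theta)|^2\,d\theta .$$
Let $(\sigma,\tau)\in P_\ell$. Average the inequality
$$|f(\sigma)-f(\tau)|^2\le2|f(\sigma)-f(\theta)|^2+2|f(\tau)-f(\theta)|^2$$
over $\theta$ in a shortest arc from $\sigma$ to $\tau$. This gives $|f(\sigma)-f(\tau)|^2\le4m_\ell(\sigma)+4m_\ell(\tau)$.

On $P_\ell$ we also have $|\gamma(\sigma)-\gamma(\tau)|\ge\ell/(2D)$. So (2), applied to $\mu$, gives for each $\sigma$
$$\int_{\{\tau:(\sigma,\tau)\in P_\ell\}}\frac{d\tau}{|\gamma(\sigma)-\gamma(\tau)|^2}\le\frac{4\lambda D}\ell .$$
Therefore
$$E(f)\le32\lambda D\sum_\ell\frac1\ell\int m_\ell=32\lambda D\iint|f(\sigma)-f(\theta)|^2\sum_{\ell\ge d(\sigma,\theta)}\ell^{-2}\,d\sigma\,d\theta\le\frac{128}3\lambda DS.\qquad\square$$

## 4. From a zero of $\Delta_K$ to a vector field

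**Lemma 8.** *Suppose $\Delta_K(e^s)=0$. Then there is a smooth vector field $W$, compactly supported in $\Omega$, such that*
$$\operatorname{curl}W+sA_0\times W=0,\tag{5}$$
*and such that $W$ is not of the form $\nabla v+svA_0$ for any smooth function $v$ on $\Omega$.*

*Proof.* For $t\in\mathbb C\setminus\{0,1\}$, let $\mathbb C_t$ be the rank one local system on $\Omega$ on which a meridian acts by $t$. The theorem of Burde and de Rham [2, 13] says that $H^1(\Omega;\mathbb C_t)\ne0$ if and only if $\Delta_K(t)=0$. Indeed, this group is the space of module homomorphisms from the Alexander module to $\mathbb C_t$. Take $t=e^{-s}$. It is a zero of $\Delta_K$ by the symmetry of $\Delta_K$, and $t\ne1$.

Let $\alpha$ be the closed 1-form dual to $A_0$. The connection $d_s=d+s\alpha$ is flat, and its parallel sections form the local system $\mathbb C_t$. By de Rham's theorem with local coefficients, there is a smooth $d_s$-closed 1-form $\xi$ on $\Omega$ that is not $d_s$-exact.

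Since $\Gamma$ is tame, it has a bounded open neighbourhood $O$ such that $O\setminus\Gamma$ is homotopy equivalent to a torus containing a meridian. A nontrivial rank one local system on a torus has zero cohomology. Let $O'$ be the exterior of a closed ball containing $\overline O$. It is simply connected. Hence $\xi=d_sh$ on $(O\setminus\Gamma)\cup O'$ for some smooth function $h$.

Choose a smooth cutoff $\chi$ supported in $O\cup O'$ and equal to one near $\Gamma$ and near infinity. Let $W$ be dual to $\xi-d_s(\chi h)$. $\square$

## 5. The main inequality

**Proposition 9.** *If $\Delta_K(e^s)=0$ and $C_1\lambda|s|\le\frac12$, then*
$$4\le M|s|\,(1+4C_2\lambda|s|).$$

*Proof.* Fix $W$ as in Lemma 8 and extend it by zero. Take $\varepsilon<\operatorname{dist}(\Gamma,\operatorname{supp}W)$. Then (5) holds on all of $\mathbb R^3$ with $A$ in place of $A_0$.

**Step 1: choice of gauge.** We construct a bounded smooth function $g=g_\varepsilon$ on $\mathbb R^3$ with $g(0)=0$ and
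$$\operatorname{div}(W+\nabla g+sgA)=0,\qquad|\nabla g|\le HU^{1/3},\tag{6}$$
where $H$ does not depend on $\varepsilon$.

Consider the Banach space of continuous vector fields $X$ with finite norm $\sup|X|/U^{1/3}$. By the first inequality of Lemma 5, the operator $TX=(\nabla N)*(A\cdot X)$ has norm at most $C_1\lambda$ on this space. The field $X_0=(\nabla N)*\operatorname{div}W$ is $O((1+|x|)^{-2})$ and does not depend on $\varepsilon$, so its norm is bounded uniformly in $\varepsilon$. Since $C_1\lambda|s|\le\frac12$, the equation
$$X=X_0+sTX$$
has a solution with $|X|\le HU^{1/3}$, where $H$ is independent of $\varepsilon$.

The function $k=\operatorname{div}W+sA\cdot X$ is continuous and $O((1+|x|)^{-8/3})$. Hence $g=N*k-(N*k)(0)$ is bounded and $C^1$, with $\nabla g=X$. In the sense of distributions,
$$-\operatorname{div}\nabla g=\operatorname{div}W+sA\cdot\nabla g .$$
By elliptic regularity $g$ is smooth. Since $\operatorname{div}A=0$, this proves (6).

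By (3), (6) and Jensen's inequality, $\int_{B(x,R)}|\nabla g|\lesssim H\lambda^{1/3}R^{2+2/3}$ for every ball. Morrey's lemma [8, Theorem 7.19] turns this into the Hölder bound
$$|g_\varepsilon(x)-g_\varepsilon(y)|\le H'|x-y|^{2/3},\tag{7}$$
with $H'$ independent of $\varepsilon$. The constants $H$ and $H'$ will be used only to justify convergence.

**Step 2: an integral equation.** Put $Y=W+\nabla g$ and $\omega=Y+sgA$. By (5) and $\operatorname{curl}A=J$,
$$\operatorname{curl}\omega=-sA\times W+s\nabla g\times A+sgJ=s(gJ-A\times Y).$$
Since $\operatorname{div}\omega=0$, the field $\omega-s\mathcal B(gJ-A\times Y)$ is harmonic on $\mathbb R^3$. For fixed $\varepsilon$, we have $\omega=O(U^{1/3})$ and $gJ-A\times Y=O(U^{4/3})$. By Lemma 5, the harmonic field is $O(U^{1/3})$, so it tends to zero at infinity. It therefore vanishes, and
$$Y=s\bigl(\mathcal B(gJ)-gA\bigr)-s\mathcal B(A\times Y).\tag{8}$$

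Put $Z=Y+s(g-g^*)A$. Then $A\times Z=A\times Y$, and (8) becomes
$$Z=s\beta_g-s\mathcal B(A\times Z).$$
The norm $\|Z\|$ is finite, because $Z=O(U^{1/3})$ and $U^{5/3}$ is integrable. Lemma 5 gives $\|Z\|\le|s|\|\beta_g\|+\frac12\|Z\|$. By Lemma 6,
$$\|Z\|\le2|s|\bigl(C_2\lambda E_\varepsilon(g)\bigr)^{1/2}.\tag{9}$$

**Step 3: testing along the curve.** Let $\Psi$ be a Lipschitz function on $\mathbb R^3$. Take the dot product of (8) with $\Psi J$ and integrate. The supports of $W$ and $J$ are disjoint, so the left side is $\int\Psi J\cdot\nabla g$.

The first term on the right is
$$s\iint\Psi(x)\bigl(g(y)-g(x)\bigr)G(x,y)\,dx\,dy,\qquad G(x,y)=\frac{\det(J(x),J(y),x-y)}{4\pi|x-y|^3}.$$
The kernel $G$ is symmetric, so this term equals
$$-\frac s2\iint\bigl(\Psi(x)-\Psi(y)\bigr)\bigl(g(x)-g(y)\bigr)G(x,y)\,dx\,dy .$$
Since $|G(x,y)|\le\rho(x)\rho(y)/(4\pi|x-y|^2)$, its modulus is at most $\frac{|s|}{8\pi}E_\varepsilon(\Psi)^{1/2}E_\varepsilon(g)^{1/2}$.

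By the symmetry of $\mathcal B$ and the identity $A\cdot(A\times Z)=0$, the second term on the right is
$$-s\int\mathcal B(\Psi J)\cdot(A\times Z)=-s\int\beta_\Psi\cdot(A\times Z).$$
Its modulus is at most $\frac{|s|}{4\pi}\|\beta_\Psi\|\|Z\|$. Using Lemma 6 and (9), we obtain
$$\Bigl|\int\Psi J\cdot\nabla g_\varepsilon\Bigr|\le\eta\,E_\varepsilon(\Psi)^{1/2}E_\varepsilon(g_\varepsilon)^{1/2},\qquad\eta=\frac{|s|}{8\pi}(1+4C_2\lambda|s|).\tag{10}$$

**Step 4: the limit $\varepsilon\to0$.** By (7) and the Arzelà–Ascoli theorem, $g_\varepsilon$ converges locally uniformly to a function $g_0$ along some sequence $\varepsilon\to0$. All limits below are taken along this sequence. Put $f=g_0\circ\gamma$. This is the function of fixed points described in the introduction. It is $\frac23$-Hölder, so $Q(f)<\infty$ by (4).

We claim that $E_\varepsilon(g_\varepsilon)\to E(f)$. By (7), the pairs with $|y-z|\le r$ contribute at most
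$$H'^2\iint_{|y-z|\le r}|y-z|^{-2/3}\,d\nu(y)\,d\nu(z)\lesssim H'^2\lambda r^{1/3},$$
uniformly in $\varepsilon$. The same bound holds for $g_0$ and $\mu$. Away from the diagonal, the integrands converge uniformly on compact sets, and $\nu\to\mu$ weakly with uniformly bounded supports. This proves the claim.

Let $\psi$ be a trigonometric polynomial. Since $D<\infty$, the function $\psi\circ\gamma^{-1}$ is Lipschitz on $\Gamma$ for the Euclidean distance. Extend it to a Lipschitz function $\Psi$ on $\mathbb R^3$. The argument just given shows that $E_\varepsilon(\Psi)\to E(\psi)$.

Write $\psi_v(\tau)=\Psi(\gamma(\tau)+v)$ for $v\in\mathbb R^3$. The definition of $J$ and integration by parts on $\mathbb T$ give
$$\int\Psi J\cdot\nabla g_\varepsilon=-\int\varphi_\varepsilon(v)\int_{\mathbb T}g_\varepsilon(\gamma(\tau)+v)\,\psi_v'(\tau)\,d\tau\,dv .$$
The functions $\psi_v$ are uniformly Lipschitz and converge uniformly to $\psi$ as $v\to0$. Hence $\psi_v'\to\psi'$ weak-$*$ in $L^\infty$. Also $g_\varepsilon(\gamma(\tau)+v)\to f(\tau)$ uniformly in $\tau$ and in $|v|\le\varepsilon$. So the expression tends to $-\int f\psi'$. Now (10) and Lemma 7 yield
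$$\Bigl|\int_{\mathbb T}f\psi'\Bigr|\le\eta\,E(\psi)^{1/2}E(f)^{1/2}\le4\pi^2M\eta\,Q(\psi)^{1/2}Q(f)^{1/2}.\tag{11}$$

**Step 5: $f$ is not constant.** Suppose that $f$ equals a constant $b$. Then $E_\varepsilon(g_\varepsilon)\to0$. By (9) and the uniform lower bound on $U$,
$$Z=W+\nabla g_\varepsilon+s(g_\varepsilon-g_\varepsilon^*)A\longrightarrow0\quad\text{in }L^2_{\rm loc}(\mathbb R^3).$$
Each value of $g_\varepsilon^*$ is an average of values of $g_\varepsilon$ within distance $\varepsilon$ of $\Gamma$. Hence $g_\varepsilon^*\to b$ uniformly. On any compact subset of $\Omega$, we have $A=A_0$ for small $\varepsilon$. So $v=b-g_0$ satisfies
$$\nabla v+svA_0=W$$
on $\Omega$, in the sense of distributions. Since $v$ is continuous and $A_0,W$ are smooth on $\Omega$, this equation shows inductively that $v$ is smooth on $\Omega$. This contradicts Lemma 8. Therefore $0<Q(f)<\infty$.

**Step 6: conclusion.** In (11), take
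$$\psi(\tau)=\sum_{0<|n|\le m}\operatorname{sgn}(n)\,\overline{\hat f(n)}\,e^{-in\tau}.$$
Then $Q(\psi)=\sum_{|n|\le m}|n||\hat f(n)|^2$ and $\int f\psi'=-2\pi i\,Q(\psi)$. Letting $m\to\infty$ gives
$$2\pi Q(f)\le4\pi^2M\eta\,Q(f).$$
Hence $1\le2\pi M\eta$, which is the assertion. $\square$

**Proof of Theorem 1.** (a) If $C_1\lambda|s|>\frac12$, then $\lambda D|s|>1/(2C_1)$, since $D\ge1$. Otherwise, Proposition 9 gives
$$4\le43\lambda D|s|\,(1+2C_2/C_1).$$
In both cases $\lambda D|s|$ is at least a positive absolute constant.

(b) Put $R=2|s|^{-1/2}$ and $C=\max(32C_1,64C_2)$. If $D\ge R$ or $R\le32C_1$, there is nothing to prove. Otherwise, (1) gives
$$\lambda|s|\le\frac{16D}{R^2}<\frac{16}R<\frac1{2C_1}.$$
So Proposition 9 applies. Using $M\le D^2$ and $D<R$, we get
$$1\le\frac{D^2}{R^2}\Bigl(1+\frac{64C_2}R\Bigr)\le\frac DR+\frac{64C_2}R .$$
Thus $D\ge R-C$. $\square$

## 6. Applications and sharpness

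The standard facts on Alexander polynomials used here can be found in [3].

**Proof of Corollary 2.** The number $\zeta=e^{2\pi i/(pq)}$ is a simple zero of
$$\Delta_{T_{p,q}}(t)=\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)} .$$
The sum $T_{p,q}\#L$ has Alexander polynomial $\Delta_{T_{p,q}}(t)\Delta_L(t)$. The $(p,q)$-cable of $L$ has Alexander polynomial $\Delta_{T_{p,q}}(t)\Delta_L(t^p)$. Both vanish at $\zeta$.

Suppose $K$ is concordant to $T_{p,q}$. By Fox and Milnor [7], the product $\Delta_K\Delta_{T_{p,q}}$ equals $F(t)F(t^{-1})$ up to a unit, for some $F\in\mathbb Z[t]$. Such a product vanishes to even order at every point of the unit circle. Hence $\Delta_K(\zeta)=0$.

In each case, apply Theorem 1(b) with $s=2\pi i/(pq)$. $\square$

**Proof of Corollary 3.** Let $P(t,y)$ be the Alexander polynomial of the link formed by $K$ and the twisting circle, with $y$ corresponding to the circle. Twisting is a homeomorphism of link exteriors, and it changes the polynomial to $P(t,yt^{nw})$, up to the sign convention for $n$. Torres's formula [15] gives, up to units,
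$$P(t,t^{nw})=(1+t+\dots+t^{w-1})\,\Delta_{K_n}(t),\qquad P(1,y)=1+y+\dots+y^{w-1}.$$

As $|n|\to\infty$, the entire functions $z\mapsto P(e^{z/n},e^{wz})$ converge locally uniformly to $P(1,e^{wz})$. The limit is not identically zero, and it vanishes at $z=2\pi i/w^2$. By Hurwitz's theorem, the functions have zeros $z_n\to2\pi i/w^2$. The factor $1+t+\dots+t^{w-1}$ is nonzero near $t=1$, so $\Delta_{K_n}(e^{z_n/n})=0$ for large $|n|$. Apply Theorem 1(b) with $s=z_n/n$. $\square$

**Proof of Corollary 4.** The Conway polynomial of $K$ has the form $\prod_j(1-z^2/z_j^2)$, with at most $m$ factors. Each root can be written as $z_j=\pm2\sinh(s_j/2)$, where $\Delta_K(e^{s_j})=0$ and $|\operatorname{Im}s_j|\le\pi$. The identity $|\sinh(a+ib)|^2=\sinh^2a+\sin^2b$ gives $|z_j|\ge\frac2\pi|s_j|$. By Theorem 1(a) and (1), $|s_j|\ge c/(4\delta(K)^2)$. Hence $|z_j|^{-2}\le C'\delta(K)^4$, and expanding the product gives the bound on $a_{2k}$.

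The twist knot with $n$ crossings has genus one and $|a_2|=\lfloor(n-1)/2\rfloor$. This gives the second assertion.

Finally, bounds on genus and distortion leave only finitely many Conway polynomials, so they bound the determinant. By Bankwitz's theorem (see [3]), the crossing number of an alternating knot is at most its determinant. $\square$

**Sharpness.** Let $p\ge2$, $k\ge1$ and $q=kp+1$. Consider the torus of revolution with radii $2$ and $1/k$, equipped with the Euclidean distance of $\mathbb R^3$. Its standard parametrization by the flat torus $(\mathbb R/\mathbb Z)\times(\mathbb R/k^{-1}\mathbb Z)$ is bi-Lipschitz, with absolute constants. Let $\Gamma$ be the representative of $T_{p,q}$ given in flat coordinates by
$$\theta\mapsto(u,v)=(p\theta,\ q\theta/k),\qquad\theta\in\mathbb R/\mathbb Z .$$

This curve has slope at most $3/2$ and meets each circle $u=\text{const}$ in $p$ points. Hence $\lambda(\Gamma)\lesssim p$. Its speed is at most $2p$, and the $2k$-Lipschitz map $(u,v)\mapsto k(v-u)\in\mathbb R/\mathbb Z$ recovers $\theta$. Hence $\delta(\Gamma)\lesssim kp\le q$.

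Together with Theorem 1(a), this shows that the infimum of $\lambda(\Gamma)\delta(\Gamma)$ over representatives of $T_{p,kp+1}$ lies between two absolute positive multiples of $pq$. For $T_{2,q}$, it has order exactly $q$. Taking $k=1$ gives $\delta(T_{p,p+1})\lesssim p$, while $|s|=2\pi/(p(p+1))$. So the exponent $1/2$ in Theorem 1(b) cannot be increased.

## References

1. R. Blair, M. Campisi, S. A. Taylor, M. Tomova, *Distortion and the bridge distance of knots*, J. Topol. 13 (2020), 669–682.
2. G. Burde, *Darstellungen von Knotengruppen*, Math. Ann. 173 (1967), 24–33.
3. G. Burde, H. Zieschang, *Knots*, 2nd ed., de Gruyter, 2003.
4. J. Cantarella, D. DeTurck, H. Gluck, *The Biot–Savart operator for application to knot theory, fluid dynamics, and plasma physics*, J. Math. Phys. 42 (2001), 876–905.
5. E. Denne, J. M. Sullivan, *The distortion of a knotted curve*, Proc. Amer. Math. Soc. 137 (2009), 1139–1148.
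6. C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983), 129–206.
7. R. H. Fox, J. W. Milnor, *Singularities of 2-spheres in 4-space and cobordism of knots*, Osaka J. Math. 3 (1966), 257–267.
8. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
9. M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.
10. M. Gromov, L. Guth, *Generalizations of the Kolmogorov–Barzdin embedding estimates*, Duke Math. J. 161 (2012), 2549–2603.
11. I. Izmestiev, *On the hull numbers of torus links*, arXiv:math/0412139 (2004).
12. J. Pardon, *On the distortion of knots on embedded surfaces*, Ann. of Math. 174 (2011), 637–646.
13. G. de Rham, *Introduction aux polynômes d'un nœud*, Enseign. Math. 13 (1967), 187–194.
14. L. Studer, *Note on the distortion of $(2,q)$-torus knots*, Enseign. Math. 62 (2016), 109–116.
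15. G. Torres, *On the Alexander polynomial*, Ann. of Math. 57 (1953), 57–89.
16. S. Vasudevan, *Knot distortion via curve combinatorics*, arXiv:2510.01095 (2025).
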